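\documentclass[10pt]{amsart}
\usepackage[paper=a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cor}[1]{\langle\!\langle #1\rangle\!\rangle}
\numberwithin{equation}{section}

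\begin{document}

\title[The abelian/non-abelian correspondence]{The abelian/non-abelian correspondence via Lagrangian correspondences with bulk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a non-Archimedean induction in bulk-deformed Floer theory, we adjust the bulk parameters of two closed symplectic manifolds so that the class of a suitable Lagrangian correspondence intertwines their big quantum connections. In particular, we prove the abelian/non-abelian correspondence conjectured by Ciocan-Fontanine--Kim--Sabbah, and extend it from projective varieties to free symplectic quotients of arbitrary closed Hamiltonian manifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about the genus zero Gromov--Witten theory of symplectic quotients. We write `GW' for `Gromov--Witten' throughout.

Let $G$ be a compact connected Lie group with maximal torus $T$ and Weyl group $W$. Let $G$ act on a closed connected symplectic manifold $Z$ with moment map $\mu$, and let $\mu_T$ be the induced moment map of $T$. We assume that $\mu^{-1}(0)$ is non-empty, that $G$ acts freely on it, and that $T$ acts freely on $\mu_T^{-1}(0)$. Put
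\begin{equation}\label{eq:XY}
X:=\mu^{-1}(0)/G,\qquad Y:=\mu_T^{-1}(0)/T.
\end{equation}
Ellingsrud--Str{\o}mme \cite{ES} and Martin \cite{Ma} identified $H^*(X)$ with the $W$-anti-invariant part of $H^*(Y)$. Starting from a formula of Hori--Vafa \cite{HV} for Grassmannians, Bertram, Ciocan-Fontanine, and Kim \cite{BCK1,BCK2} proposed a quantum version of this identification. Ciocan-Fontanine, Kim, and Sabbah then conjectured that, for projective $Z$, the whole Frobenius manifold of $X$ is carried by the anti-invariant part of the big quantum cohomology of $Y$, after a change of variables and a change of signs \cite[Conjecture 3.7.1]{CKS}. This is the \emph{abelian/non-abelian correspondence}.

The conjecture was proved for partial flag manifolds of type A in \cite{CKS}. Versions of it are known for quiver flag varieties \cite{Kal}, for flag bundles \cite{CLS}, and for quasimap $I$-functions of quotients of vector spaces \cite{We}. For projective $Z$, Gonz\'alez--Woodward \cite{GW} obtained an abelianization formula from gauged GW theory. In their formula the two sides are composed with quantum Kirwan maps, and the abelian side is twisted by the roots. Pomerleano--Teleman \cite{PT} describe the small quantum cohomology of monotone quotients. In this paper we prove the Frobenius manifold statement for every $Z$ as above. We need no algebraic structure, no positivity of $c_1$, and no auxiliary torus action.

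We first describe the objects to be compared. For a closed symplectic manifold $M$, a class $\ep\in H^2(M;\Z/2)$ and an even bulk parameter $\fb$, let $\cor{a,c}^{M,\ep}_\fb$ be the generating series of genus zero GW invariants with insertions $a,c,\fb,\dots,\fb$, in which the class $\beta$ is counted with the sign $(-1)^{\ep\cdot\beta}$. The \emph{two-point operator} $D^{M,\ep}_\fb$ is defined by $(D^{M,\ep}_\fb a,c)=\cor{a,c}^{M,\ep}_\fb$. It is the Hessian of the GW potential, and its derivatives are the big quantum products. We omit $\ep$ when it is zero.

A \emph{fibered coisotropic submanifold} of a closed symplectic manifold $Y$ is a closed connected submanifold $\iota\colon C\to Y$ with an oriented fiber bundle $\pi\colon C\to X$ over a symplectic manifold, such that $\iota^*\omega_Y=\pi^*\omega_X$ and the dimension of the fiber equals the codimension of $C$. It defines a map
\[
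\Psi:=\iota_!\,\pi^*\colon H^*(X)\to H^*(Y).
\]
The simplest fibers are even-dimensional spheres. They occur, for instance, as vanishing cycles when $Y$ acquires transversal ordinary double points along a submanifold $X$ of even complex codimension.

\begin{thmx}[Theorem \ref{thm:sphere}]\label{thmA}
Let $C\subset Y$ be a fibered coisotropic submanifold which is the sphere bundle of an oriented real vector bundle $V\to X$ of odd rank at least three. For a formal even bulk parameter $\tau$ orthogonal to the image of $\Psi$, there is a unique even bulk parameter $\sigma(\tau)$ on $X$ such that
\[
D^Y_\tau\circ\Psi=\Psi\circ D^{X,w_2(V)}_{\sigma(\tau)}.
\]
\end{thmx}

We now return to \eqref{eq:XY}. Here $C:=\mu^{-1}(0)/T$ is a fibered coisotropic submanifold of $Y$ with base $X$ and fiber $G/T$. Each root $\alpha$ defines a line bundle $L_\alpha$ on $Y$. Let $r$ be the number of positive roots, and set
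\begin{equation}\label{eq:varpi}
\varpi:=\prod_{\alpha>0}c_1(L_\alpha),\qquad \ep:=\sum_{\alpha>0}c_1(L_\alpha)\bmod 2.
\end{equation}
The map $\Psi$ lifts a class of $X$ to $Y$ and multiplies it by $\varpi$. Our main result is the following.

\begin{thmx}[Theorem \ref{thm:main} and Corollary \ref{cor:CKS}]\label{thmB}
Let $\tau$ be a formal point of $H^{\ev}(Y)^W$. There is a unique $\sigma(\tau)$ with $\Psi(\sigma(\tau))=D^{Y,\ep}_\tau\varpi$. For all $u,v\in H^*(X)$ and $\xi\in H^{\ev}(Y)^W$, it satisfies
\begin{enumerate}
\item $\displaystyle \cor{u,v}^X_{\sigma(\tau)}=\frac{(-1)^r}{|W|}\,\cor{\Psi u,\Psi v}^{Y,\ep}_\tau$,
\item $\xi *_\tau\Psi(v)=\Psi\big(\partial_\xi\sigma *_{\sigma(\tau)}v\big)$,
\item $\Psi\big(J^X(\sigma(\tau),z)\big)=z\,\partial_\varpi J^{Y,\ep}(\tau,z)$, where $J$ denotes the big $J$-function.
\end{enumerate}
In particular, the conjecture of Ciocan-Fontanine--Kim--Sabbah holds.
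\end{thmx}

The method is taken from the work of Cho, Kim, and Oh \cite{CKO} on Gelfand--Cetlin fibers. They fix a Lagrangian first and regard the bulk parameter as an unknown. Although only a restricted supply of bulk classes is at their disposal, they solve for it along the energy filtration so that the Floer-theoretic equation on the chosen Lagrangian holds. We do the same for the Lagrangian $C\subset Y^-\times X$. Our supply consists of the \emph{split} classes $1\otimes t-\tau\otimes1$, for which the GW theory of the product is determined by the factors. The Maurer--Cartan equation of $C$ then forces $\Psi$ to intertwine the two-point operators, and a uniqueness statement supplies the Weyl invariance. The outcome is Theorem \ref{thm:corr}, which applies to general Lagrangian correspondences.

\begin{example}
Let $G=\mathrm U(2)$, $X=\mathrm{Gr}(2,3)=\C P^2$ and $Y=\C P^2\times\C P^2$, with hyperplane classes $h$ and $H_1,H_2$. Then
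\[
\Psi(1)=H_1-H_2,\qquad \Psi(h)=H_1^2-H_2^2,\qquad \Psi(h^2)=H_1^2H_2-H_1H_2^2,
\]
and $\sigma(0)=0$ for degree reasons. Because of $\ep$, the quantum relations on $Y$ are $H_i^3=-Q$. Hence $(H_1+H_2)*\Psi(h^2)=Q\,\Psi(1)$, which is the relation $h^3=Q$ on $X$.

The change of variables can be non-trivial already at $\tau=0$. Let $C$ be a Lagrangian sphere in the monotone cubic surface, so that $X$ is a point. The sum of $([C]\cdot\ell)\,\ell$ over the $27$ lines $\ell$ is $-6[C]$. Thus $\sigma(0)=-6Q$ in Theorem \ref{thmA}, in agreement with the disc count in \cite{Sh}.
\end{example}

\begin{remark}
That obstructions coming from ambient cohomology can be removed by a bulk-deformation is due to Fukaya--Oh--Ohta--Ono \cite[Section 3.8.5]{FOOO}. Lau--Leung--Li \cite{LLL} and Xiao \cite{Xi} applied this to the moment level $\mu^{-1}(0)\subset Z^-\times X$, in connection with Teleman's conjecture. We use instead a correspondence between the two quotients. Its fiber has non-zero Euler characteristic, so its ordinary homology class already sees all of $H^*(X)$. Floer theory of coisotropic sphere bundles in monotone manifolds was developed by Perutz \cite{Pe} and Wehrheim--Woodward \cite{WW}. We do not treat orbifold quotients, equivariant invariants, or higher genus.
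\end{remark}

\section{Lagrangian Floer theory and two-point operators}\label{sec:review}

In this section, we fix our conventions for GW invariants. We then state the result from Lagrangian Floer theory on which the paper depends.

\subsection{Two-point operators}

Cohomology has complex coefficients unless indicated otherwise, and symplectic manifolds are connected. We use the following notation.
\begin{itemize}
\item $\mathcal G\subset\R_{\ge0}$ is a submonoid with finitely many elements below any bound. It contains the areas of all holomorphic spheres and discs under discussion, for fixed compatible almost complex structures. It exists by Gromov compactness.
\item $R:=\C[\![Q^{\mathcal G}]\!][\![s_1,\dots,s_N]\!]$, where $N\geq0$ is arbitrary. The \emph{weight} of a monomial $Q^\lambda s^m$ is $\lambda+|m|$. Only finitely many monomials have weight below a given bound.
\item $R_+\subset R$ is the ideal of series without constant term. For a vector space $V$, we write $V\otimes R$ for the space of such formal series with coefficients in $V$.
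\item $\vartheta$ is the derivation of $R$ that multiplies each monomial by its weight. It is injective on $R_+$.
\end{itemize}
A \emph{formal point} of a space with basis $\xi_1,\dots,\xi_N$ is the element $\sum_i s_i\xi_i$.

GW invariants are the symplectic ones \cite{FO}. We use the Kontsevich--Manin axioms and the product formula \cite{Be,HS}. For projective manifolds these invariants agree with the algebraic ones, see \cite{LT,Si}.

Let $(M,\omega)$ be closed, $\ep\in H^2(M;\Z/2)$ and $\fb\in H^{\ev}(M)\otimes R_+$. Put
\[
\cor{a_1,\dots,a_j}^{M,\ep}_\fb:=\sum_{\beta}\sum_{k\ge0}\frac{(-1)^{\ep\cdot\beta}\,Q^{\omega(\beta)}}{k!}\,
\langle a_1,\dots,a_j,\fb,\dots,\fb\rangle_{0,j+k,\beta},
\]
omitting the terms with $\beta=0$ and $j+k<3$. With respect to the Poincar\'e pairing, define
\[
(D_\fb a,c):=\cor{a,c}_\fb,\qquad (a*_\fb c,d):=\cor{a,c,d}_\fb.
\]
The operator $D_\fb$ preserves parity, is self-adjoint, and has coefficients in $R_+$. The mapping-to-a-point, fundamental class and divisor axioms give
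\begin{gather}
D_\fb\equiv \fb\,\cup\ \bmod Q^{>0},\qquad D_\fb1=\fb,\label{eq:D1}\\
\frac{\partial D_\fb}{\partial s_i}=\frac{\partial\fb}{\partial s_i}\,*_\fb\,,\qquad
\vartheta D_\fb=(\vartheta\fb+[\omega])*_\fb\ -\ [\omega]\cup.\label{eq:D2}
\end{gather}

Let $S_\fb(z)=1+\sum_{j\ge1}S_jz^{-j}$ be the fundamental solution of the quantum connection, given by $(S_\fb a,c)=(a,c)+\cor{a,c/(z-\psi)}_\fb$, see \cite{Gi}. At a formal point of $H^{\ev}(M)$ it satisfies $z\partial_\xi S=S\circ(\xi*)$, and the $J$-function is $J=zS(1)$. By this equation and the divisor equation, the coefficients $S_j$ with $j\geq1$, which have entries in $R_+$, are determined by the recursion
\begin{equation}\label{eq:S}
\vartheta S_{j+1}=S_j\circ\big(\vartheta D_\fb+[\omega]\cup\big)-[\omega]\cup S_j,\qquad S_0=1.
\end{equation}

\subsection{Bulk-deformations}

Let $i\colon L\to M$ be a closed connected oriented Lagrangian submanifold with $w_2(L)=i^*\ep$. Choose a relative spin structure with background class $\ep$.

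Fukaya--Oh--Ohta--Ono construct cochain complexes $(C(M),\delta)$ and $(C(L),\delta)$ computing the cohomology of $M$ and $L$, together with multilinear operators $\fq_{\ell,k,\lambda}$ and $\fp_{\ell,k,\lambda}$ for $\ell,k\geq0$ and $\lambda\in\mathcal G$. Both count holomorphic discs of area $\lambda$, with $\ell$ interior inputs from $C(M)$ and $k$ boundary inputs from $C(L)$. The output of $\fq$ is at a boundary point and lies in $C(L)$. The output of $\fp$ is at an interior point and lies in $C(M)$, and $\fp$ is defined on cyclically invariant tensors of boundary inputs. For a cocycle $\fb\in C^{\ev}(M)\otimes R_+$, set
\[
\fm^\fb_k:=\sum_{\ell,\lambda}\frac{Q^\lambda}{\ell!}\,\fq_{\ell,k,\lambda}(\fb^{\otimes\ell};\,\cdot\,),\qquad
\fp^\fb:=\sum_{\ell,k,\lambda}\frac{Q^\lambda}{\ell!}\,\fp_{\ell,k,\lambda}(\fb^{\otimes\ell};\,\cdot\,).
\]
Let $\widehat d^{\,\fb}$ be the coderivation of the bar complex of $C(L)$ defined by the $\fm_k^\fb$. It preserves cyclically invariant tensors. We record the structure equations in the form of generating series. As they are multilinear identities, they hold over $R$.

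\begin{theorem}[Theorems 3.8.9 and 3.8.32, and Section 3.8.9 in \cite{FOOO}]\label{thm:FOOO}\leavevmode
\begin{enumerate}
\item The operators $\fm_k^\fb$, $k\geq0$, form a $\Z/2$-graded curved $A_\infty$-structure.
\item We have $\fq_{0,0,0}=0$. Up to sign, $\fq_{0,1,0}$ is $\delta$, and $\fq_{1,0,0}$ is a cochain map inducing $i^*$.
\item For a cyclically invariant tensor $\mathbf x$ of positive length,
\[
\delta\,\fp^\fb(\mathbf x)+\fp^\fb(\widehat d^{\,\fb}\mathbf x)=0.
\]
For the empty tensor $1$, the cochain $\delta\,\fp^\fb(1)+\fp^\fb(\widehat d^{\,\fb}1)$ is a cocycle representing $\pm D^{M,\ep}_{[\fb]}\,\PD[L]$.
\end{enumerate}
\end{theorem}

The exceptional term in (3) has the following origin. If a disc has no boundary marked point, its boundary circle can shrink to a point. This codimension one degeneration leaves a sphere that meets $L$ and carries the output and the bulk insertions. Its orientation differs from the complex one by $(-1)^{\ep\cdot\beta}$. See also \cite{ST}, where this relation and its sign are worked out with differential forms under regularity assumptions, and \cite{AFOOO} for a recent account of the open--closed operators.

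For $b\in C^{\mathrm{odd}}(L)\otimes R_+$, define the even cochain
\[
\fm(\fb,b):=\sum_{k\ge0}\fm_k^\fb(b,\dots,b).
\]
The $A_\infty$-relations give
\begin{equation}\label{eq:bianchi}
\sum_{k,l\ge0}\fm^\fb_{k+l+1}\big(b^{\otimes k},\fm(\fb,b),b^{\otimes l}\big)=0.
\end{equation}

\begin{corollary}\label{cor:MC}
If $\fm(\fb,b)=0$, then $D^{M,\ep}_{[\fb]}\,\PD[L]=0$.
\end{corollary}

\begin{proof}
The tensor $e^b:=\sum_{k\geq0}b^{\otimes k}$ is cyclically invariant, because $b$ is even in the shifted grading. Moreover, $\widehat d^{\,\fb}e^b=e^b\otimes\fm(\fb,b)\otimes e^b=0$. Summing Theorem \ref{thm:FOOO} (3) over the terms of $e^b$, we find that $\pm D_{[\fb]}\PD[L]$ is represented by the coboundary $\delta\,\fp^\fb(e^b)$.
\end{proof}

\section{Solvability of the intertwining equation}\label{sec:solve}

In this section, we prove a general theorem on Lagrangian correspondences. Theorems \ref{thmA} and \ref{thmB} are deduced from it in Section \ref{sec:fibered}.

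\subsection{Outline}

We want to solve the \emph{intertwining equation} $D^Y_\tau\Psi=\Psi D^X_t$ for the pair $(\tau,t)$. This is a matrix equation, and it has in general many more components than unknowns. Corollary \ref{cor:MC} replaces it by the Maurer--Cartan equation of $C$, whose obstructions lie in the much smaller space $H^{\ev}(C)$. We proceed in three steps.
\begin{enumerate}
\item Solve $D_\fb\PD[L]=0$, moving $\fb$ only in prescribed directions.
\item Show that the solution is unique.
\item For a product manifold and a split $\fb$, identify this equation with the intertwining equation.
\end{enumerate}

\subsection{Determination of the bulk parameter}

Let $L\subset M$ be as in Section \ref{sec:review}. Let $E$ be a finite dimensional vector space with a linear map $j\colon E\to H^{\ev}(M)$. The existence argument below is the obstruction theory of \cite[Section 3.8.5]{FOOO}, carried out with the bulk confined to prescribed directions as in \cite{CKO}.

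\begin{proposition}\label{prop:solve}
Suppose that $\dim L$ is even and that $i^*\circ j\colon E\to H^{\ev}(L)$ is bijective. For every $\fb_0\in H^{\ev}(M)\otimes R_+$, there is a unique $\eta\in E\otimes R_+$ such that
\[
D^{M,\ep}_{\fb_0+j\eta}\,\PD[L]=0.
\]
\end{proposition}

\begin{proof}
Fix a linear choice of representing cocycles for $H^{\ev}(M)$, which we suppress from the notation.

\smallskip
\noindent{\bf Step 1. Existence.}
We construct $\eta$ and $b$ with $\fm(\fb_0+j\eta,b)=0$ by induction on the weight. Start with $\eta=0$ and $b=0$. Since $\fq_{0,0,0}=0$, all terms of $\fm(\fb_0,0)$ have positive weight.

Suppose that, for the current $\fb=\fb_0+j\eta$ and $b$, all terms of $\fm(\fb,b)$ have weight at least $\nu>0$. Let $o$ be its part of weight $\nu$. The part of weight $\nu$ in \eqref{eq:bianchi} is $\fq_{0,1,0}(o)$. Hence $o$ is an even cocycle. By Theorem \ref{thm:FOOO} (2) and the surjectivity of $i^*j$, we can write
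\[
o=\fq_{1,0,0}(j\eta_\nu)+\fq_{0,1,0}(b_\nu),
\]
where $\eta_\nu\in E\otimes R_+$ and $b_\nu\in C^{\mathrm{odd}}(L)\otimes R_+$ have weight $\nu$.

Replace $(\eta,b)$ by $(\eta-\eta_\nu,b-b_\nu)$. This subtracts $o$ from $\fm(\fb,b)$. Every other new term contains $\eta_\nu$ or $b_\nu$, together with either a factor $Q^\lambda$ with $\lambda>0$ or a further input of positive weight. Its weight is therefore greater than $\nu$. The set of weights is discrete, so the process converges to a solution of $\fm(\fb_0+j\eta,b)=0$. Corollary \ref{cor:MC} gives the required equation.

\smallskip
\noindent{\bf Step 2. Uniqueness.}
Let $\eta\ne\eta'$ be two solutions, and let $\zeta\neq0$ be the part of lowest weight, say $\nu$, in $\eta-\eta'$. By \eqref{eq:D1}, the part of weight $\nu$ in $D_{\fb_0+j\eta}-D_{\fb_0+j\eta'}$ is the cup product with $j\zeta$. Thus $j\zeta\cup\PD[L]=0$, and so
\[
\int_L i^*j\zeta\cup i^*a=0\qquad\text{for all }a\in H^{\ev}(M).
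\]
The classes $i^*a$ exhaust $H^{\ev}(L)$. Since $\dim L$ is even, the Poincar\'e pairing is non-degenerate on $H^{\ev}(L)$. Hence $i^*j\zeta=0$, which contradicts the injectivity of $i^*j$.
\end{proof}

\subsection{Lagrangian correspondences}

Let $X$ and $Y$ be closed symplectic manifolds, and write $Y^-:=(Y,-\omega_Y)$. Let $C\subset Y^-\times X$ be a closed connected oriented Lagrangian submanifold of even dimension, with projections $p_Y$ and $p_X$. Define $\Psi\colon H^*(X)\to H^*(Y)$ by
\begin{equation}\label{eq:Psi}
(a,\Psi v)_Y=\int_Cp_Y^*a\cup p_X^*v.
\end{equation}
Assume that we are given $\ep_Y\in H^2(Y;\Z/2)$ and $\ep_X\in H^2(X;\Z/2)$ with
\begin{equation}\label{eq:spin}
w_2(C)=p_Y^*\big(w_2(Y)+\ep_Y\big)+p_X^*\ep_X.
\end{equation}

\begin{theorem}\label{thm:corr}
Let $E\subset H^{\ev}(Y)\oplus H^{\ev}(X)$ be a subspace which is mapped bijectively onto $H^{\ev}(C)$ by $(\xi,u)\mapsto p_X^*u-p_Y^*\xi$. For every pair $(\tau_0,t_0)$ of even classes with coefficients in $R_+$, there is a unique $(\tau,t)\in(\tau_0,t_0)+E\otimes R_+$ such that
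\begin{equation}\label{eq:inter}
D^{Y,\ep_Y}_\tau\circ\Psi=\Psi\circ D^{X,\ep_X}_t.
\end{equation}
Every solution of \eqref{eq:inter} also satisfies
\begin{equation}\label{eq:inter2}
\frac{\partial\tau}{\partial s_i}*_\tau\Psi(v)=\Psi\Big(\frac{\partial t}{\partial s_i}*_tv\Big),\qquad
S^{Y,\ep_Y}_\tau(z)\circ\Psi=\Psi\circ S^{X,\ep_X}_t(z).
\end{equation}
\end{theorem}

\begin{proof}
Put $M:=Y^-\times X$ and $\ep_M:=(w_2(Y)+\ep_Y)\otimes1+1\otimes\ep_X$. By \eqref{eq:spin}, the Lagrangian $C$ is relatively spin with background class $\ep_M$. Let $j(\xi,u):=1\otimes u-\xi\otimes1$. In Section \ref{sec:product} we show that
\begin{equation}\label{eq:split}
D^{M,\ep_M}_{j(\tau,t)}=1\otimes D^{X,\ep_X}_t-D^{Y,\ep_Y}_\tau\otimes1.
\end{equation}
All these operators are even and self-adjoint. For $a\in H^*(Y)$ and $v\in H^*(X)$, it follows that
\begin{align*}
\big(D_{j(\tau,t)}\PD[C],\,a\otimes v\big)_M
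&=\int_C\big(p_Y^*a\cup p_X^*D_tv-p_Y^*D_\tau a\cup p_X^*v\big)\\
&=\big(a,\ \Psi D_tv-D_\tau\Psi v\big)_Y.
\end{align*}
So \eqref{eq:inter} is equivalent to $D_{j(\tau,t)}\PD[C]=0$. The first assertion is now Proposition \ref{prop:solve} with $\fb_0=j(\tau_0,t_0)$.

The map $\Psi$ has constant coefficients. Differentiating \eqref{eq:inter} and using \eqref{eq:D2}, we obtain the first identity in \eqref{eq:inter2}. Since $C$ is Lagrangian, we have $[\omega_Y]\cup\Psi(v)=\Psi([\omega_X]\cup v)$. Thus $\Psi$ intertwines both $\vartheta D$ and $[\omega]\cup$. If it intertwines the operators $S_j$ of $X$ and $Y$, then \eqref{eq:S} gives $\vartheta\big(S^Y_{j+1}\Psi-\Psi S^X_{j+1}\big)=0$. As $\vartheta$ is injective on $R_+$, the second identity follows by induction on $j$.
\end{proof}

\section{Fibered coisotropic submanifolds}\label{sec:fibered}

In this section, we check the assumptions of Theorem \ref{thm:corr} for sphere bundles and for flag bundles. In each case we also determine which parameters $\tau$ occur.

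Let $C\subset Y$ be a fibered coisotropic submanifold whose fiber $F$ is connected of even dimension $2f>0$. Then $(\iota,\pi)$ embeds $C$ as an oriented Lagrangian submanifold of even dimension in $Y^-\times X$, and the map \eqref{eq:Psi} is $\iota_!\pi^*$. Let $T^vC$ be the vertical tangent bundle and $N_C$ the normal bundle of $C$ in $Y$. The symplectic form identifies $N_C$ with the dual of $T^vC$. Therefore
\begin{equation}\label{eq:w2}
w_2(C)=\iota^*w_2(Y)+w_2(T^vC).
\end{equation}
The integral of the Euler class $e(N_C)$ over $F$ is the self-intersection number of the zero section in $T^*F$, which is $(-1)^f\chi(F)$. Hence
\begin{equation}\label{eq:isom}
\iota^*\Psi(v)=e(N_C)\cup\pi^*v,\qquad (\Psi u,\Psi v)_Y=(-1)^f\chi(F)\,(u,v)_X.
\end{equation}
In particular, $\Psi$ is injective when $\chi(F)\neq0$.

\subsection{Proof of Theorem \ref{thmA}}

\begin{theorem}[Theorem \ref{thmA}]\label{thm:sphere}
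Suppose that $C$ is the sphere bundle of an oriented vector bundle $V\to X$ of rank $2f+1\geq3$. Let $\tau\in H^{\ev}(Y)\otimes R_+$ be orthogonal to the image of $\Psi$. There is a unique $\sigma\in H^{\ev}(X)\otimes R_+$ with $D^Y_\tau\Psi=\Psi D^{X,w_2(V)}_\sigma$.
\end{theorem}

\begin{proof}
We have $T^vC\oplus\R\cong\pi^*V$. By \eqref{eq:w2}, condition \eqref{eq:spin} holds with $\ep_Y=0$ and $\ep_X=w_2(V)$. The class $e(N_C)$ is non-zero on the fiber, so the Leray--Hirsch theorem gives
\[
H^{\ev}(C)=\pi^*H^{\ev}(X)\ \oplus\ e(N_C)\cup\pi^*H^{\ev}(X).
\]
By \eqref{eq:isom}, Theorem \ref{thm:corr} applies to $E:=\Psi(H^{\ev}(X))\oplus H^{\ev}(X)$. Starting from $(\tau,0)$, it produces $\eta,\sigma\in H^{\ev}(X)\otimes R_+$ with
\[
D^Y_{\tau+\Psi\eta}\,\Psi=\Psi\,D^{X,w_2(V)}_\sigma.
\]
Apply this identity to $v\in H^*(X)$ and pair the result with $1\in H^0(Y)$. By self-adjointness and \eqref{eq:D1}, the left side becomes $(\tau+\Psi\eta,\Psi v)_Y=\pm2(\eta,v)_X$. The right side is the integral over $C$ of a class pulled back from $X$, so it vanishes. Thus $\eta=0$.

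Finally, applying the identity to $v=1$ gives $\Psi(\sigma)=D_\tau^Y\Psi(1)$, which determines $\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Let $X$ and $Y$ be as in \eqref{eq:XY}, and put $C:=\mu^{-1}(0)/T$. These manifolds are connected \cite{Ki}. The forms $\iota^*\omega_Y$ and $\pi^*\omega_X$ have the same pullback to $\mu^{-1}(0)$, so they are equal. The fiber $G/T$ has dimension $2r$, which is the codimension of $C$ in $Y$. Thus $C$ is a fibered coisotropic submanifold, and $\chi(G/T)=|W|$.

The components of $\mu$ complementary to $\mu_T$ define a transverse section of $\bigoplus_{\alpha>0}L_\alpha$ with zero set $C$. We orient the fibers so that $\Psi(1)=\PD[C]=\varpi$. As a real bundle, $T^vC$ is the restriction of $\bigoplus_{\alpha>0}L_\alpha$. By \eqref{eq:w2}, condition \eqref{eq:spin} holds with $\ep_Y=\ep$ and $\ep_X=0$.

The group $W$ acts on $Y$ by symplectomorphisms. It preserves $C$ and commutes with $\pi$, and it changes the orientation of the fibers by the sign character. It preserves $\ep$, because it permutes the positive roots up to sign. Therefore
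\begin{equation}\label{eq:Weyl}
w\circ\Psi=\operatorname{sgn}(w)\,\Psi,\qquad w\circ D^{Y,\ep}_\tau\circ w^{-1}=D^{Y,\ep}_{w\tau}\qquad(w\in W).
\end{equation}
The next lemma is classical, see \cite{ES,Ma}.

\begin{lemma}\label{lem:classical}
The map $\iota^*\colon H^*(Y)\to H^*(C)$ is surjective, and $H^*(C)^W=\pi^*H^*(X)$. The image of $\Psi$ is the anti-invariant part of $H^*(Y)$.
\end{lemma}

\begin{proof}
For any $G$-space $P$, we have $H_T^*(P)=H_G^*(P)\otimes_{H^*(BG)}H^*(BT)$ and $H_T^*(P)^W=H_G^*(P)$. Taking $P=\mu^{-1}(0)$ gives the second claim. By Kirwan's theorem \cite{Ki}, the map $H_G^*(Z)\to H_G^*(\mu^{-1}(0))$ is surjective. Hence so is $H_T^*(Z)\to H_T^*(\mu^{-1}(0))=H^*(C)$. This map factors through $H^*(Y)$, which proves the first claim.

The anti-invariants in $H^*(BT)$ are the multiples of the product of the positive roots by elements of $H^*(BG)$. Since $H^*_T(Z)\to H^*(Y)$ is surjective, every anti-invariant class of $Y$ has the form $a\cup\varpi$ with $a$ invariant. Write $\iota^*a=\pi^*\bar a$. Then $a\cup\varpi=\Psi(\bar a)$. The opposite inclusion follows from \eqref{eq:Weyl}.
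\end{proof}

For an invariant class $a$ on $Y$, we continue to write $\bar a$ for the class on $X$ with $\iota^*a=\pi^*\bar a$.

\begin{theorem}[Theorem \ref{thmB}]\label{thm:main}
For $\tau\in H^{\ev}(Y)^W\otimes R_+$, there is a unique $\sigma(\tau)\in H^{\ev}(X)\otimes R_+$ with $\Psi(\sigma(\tau))=D_\tau^{Y,\ep}\varpi$. It satisfies $\sigma(\tau)\equiv\bar\tau\bmod Q^{>0}$ and
\begin{equation}\label{eq:main}
D^{Y,\ep}_\tau\circ\Psi=\Psi\circ D^X_{\sigma(\tau)},\qquad
S^{Y,\ep}_\tau(z)\circ\Psi=\Psi\circ S^X_{\sigma(\tau)}(z).
\end{equation}
When $\tau$ is a formal point of $H^{\ev}(Y)^W$, the identities \textup{(1)}, \textup{(2)} and \textup{(3)} of Theorem \ref{thmB} hold.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:classical}, there is a $W$-submodule $E'\subset H^{\ev}(Y)$ which $\iota^*$ maps bijectively onto the sum of the non-trivial isotypic components of $H^{\ev}(C)$. The trivial component is $\pi^*H^{\ev}(X)$. So Theorem \ref{thm:corr} applies to $E:=E'\oplus H^{\ev}(X)$. Starting from $(\tau,0)$, it gives a \emph{unique} pair $(\eta,\sigma)\in E\otimes R_+$ with
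\[
D^{Y,\ep}_{\tau+\eta}\,\Psi=\Psi\,D^X_\sigma.
\]
By \eqref{eq:Weyl} and the invariance of $\tau$, the pair $(w\eta,\sigma)$ solves the same equation for each $w\in W$. Hence $\eta$ is invariant. The module $E'$ has no non-zero invariants, so $\eta=0$. Together with \eqref{eq:inter2}, this proves \eqref{eq:main}.

Applying the first identity in \eqref{eq:main} to $1$ gives $\Psi(\sigma)=D_\tau\varpi$. This determines $\sigma$, since $\Psi$ is injective. Modulo $Q^{>0}$, we have $D_\tau\varpi\equiv\tau\cup\varpi=\Psi(\bar\tau)$.

For (1), apply the same identity to $u$, pair with $\Psi v$, and use \eqref{eq:isom}. Identity (2) is the first part of \eqref{eq:inter2}. For (3), we have $\Psi(J^X)=z\Psi S^X(1)=zS^Y(\varpi)=z\,\partial_\varpi J^Y$.
\end{proof}

\subsection{Frobenius manifolds and the Hori--Vafa formula}

We recall the construction of \cite{CKS}. Choose a graded subspace $U\subset H^{\ev}(Y)^W$, containing $1$, on which $a\mapsto\bar a$ is a bijection onto $H^{\ev}(X)$. On the formal neighborhood of $0$ in $U$, a product and a metric are defined by
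\begin{equation}\label{eq:CKS}
(\xi\circ\xi')*_\tau\varpi=\xi*_\tau\xi'*_\tau\varpi,\qquad
g(\xi,\xi')=\frac{(-1)^r}{|W|}\,\big(\xi*_\tau\varpi,\ \xi'*_\tau\varpi\big)_Y,
\end{equation}
where the product of $Y$ is taken with the signs $\ep$. The conjecture states that this is the Frobenius manifold of $X$. The identification should send the vector field $\xi$ with $\xi*_\tau\varpi=\Psi(u)$ to the flat vector field $u$.

\begin{corollary}\label{cor:CKS}
The restriction of $\sigma$ to $U$ is an isomorphism of formal Frobenius manifolds from \eqref{eq:CKS} to the even big quantum cohomology of $X$, with the stated effect on flat vector fields. Moreover, $\sigma$ carries the Euler vector field of $Y$, restricted to $H^{\ev}(Y)^W$, to that of $X$.
\end{corollary}

\begin{proof}
Since $\sigma(\tau)\equiv\bar\tau\bmod Q^{>0}$, the restriction is a formal isomorphism. Theorem \ref{thmB} (2) with $v=1$ gives
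\[
\xi*_\tau\varpi=\Psi(\partial_\xi\sigma).
\]
This proves the claim on flat vector fields and shows that $\partial_1\sigma=1$. By \eqref{eq:isom}, it also shows that $g$ is the pullback of the Poincar\'e pairing. Applying (2) once more, we get $\xi*_\tau\xi'*_\tau\varpi=\Psi(\partial_\xi\sigma*_\sigma\partial_{\xi'}\sigma)$. So $\sigma$ respects the products.

Let $\mathrm{Gr}$ multiply a class by half its degree. By the dimension axiom, the Euler vector field $\mathcal E$ satisfies $\mathcal E*=c_1\cup{}+D+[D,\mathrm{Gr}]$. The map $\Psi$ intertwines the operators $D$, and it intertwines $\mathrm{Gr}$ up to an additive constant. It intertwines $c_1\cup$ because $\iota^*TY\cong\pi^*TX\oplus(T^vC\otimes\C)$. Hence $\Psi(\partial_{\mathcal E_Y}\sigma)=\mathcal E_Y*_\tau\varpi=\Psi(\mathcal E_X)$.
\end{proof}

In \cite{CKS} the Novikov variables record curve classes rather than areas. Our result implies this finer form. Let $\Gamma$ be the dual space of $H^2(Y;\R)^W$. A class in $H_2(Y)$ defines an element of $\Gamma$ by evaluation. A class $\beta\in H_2(X)$ defines the element $h\mapsto\bar h\cdot\beta$, which determines $\beta$ modulo torsion. Define $\widehat D$ by weighting each curve class with the symbol $Q^\gamma$ of its image $\gamma\in\Gamma$. Define $\widehat\sigma$ by $\Psi(\widehat\sigma)=\widehat D_\tau\varpi$, which is possible by Lemma \ref{lem:classical}.

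\begin{lemma}
We have $\widehat D^{Y,\ep}_\tau\circ\Psi=\Psi\circ\widehat D^X_{\widehat\sigma(\tau)}$.
\end{lemma}

\begin{proof}
Let $h$ be a formal point of $H^2(Y)^W$, in new variables. Let $\rho$ be the substitution $Q^\gamma\mapsto Q^{\gamma([\omega_Y])}e^{\gamma(h)}$. The divisor axiom gives, in turn,
\[
D^Y_{\tau+h}=h\cup{}+\rho\,\widehat D^Y_\tau,\qquad
\sigma(\tau+h)=\bar h+\rho\,\widehat\sigma(\tau),\qquad
D^X_{\sigma(\tau+h)}=\bar h\cup{}+\rho\,\widehat D^X_{\widehat\sigma(\tau)}.
\]
By \eqref{eq:main} at $\tau+h$, the difference of the two sides of the lemma is killed by $\rho$. Only finitely many $\gamma$ of a given area occur, and distinct exponentials $e^{\gamma(h)}$ are linearly independent. So the difference is zero.
\end{proof}

Differentiating this identity gives Theorem \ref{thmB} (2), and hence the isomorphism of Corollary \ref{cor:CKS}, with the finer Novikov variables. For projective $Z$, the manifolds $X$ and $Y$ are the GIT quotients \cite{Ki}, and we obtain \cite[Conjecture 3.7.1]{CKS}.

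We also recover the form of the correspondence that goes back to \cite{HV,BCK2}. Write $\partial_\alpha$ for the derivative in the direction $c_1(L_\alpha)$.

\begin{corollary}
For invariant $\tau$, there is $P\in H^{\ev}(X)[z]\otimes R$, congruent to $1$ modulo $R_+$, such that
\[
\Big(\prod_{\alpha>0}z\partial_\alpha\Big)J^{Y,\ep}(\tau,z)=\Psi\big(zS^X_{\sigma(\tau)}(z)P\big).
\]
That is, the left side is the image under $\Psi$ of a point of Givental's Lagrangian cone of $X$.
\end{corollary}

\begin{proof}
The left side is $zS^Y_\tau(P')$, where $P'=\prod_{\alpha>0}\big(z\partial_\alpha+c_1(L_\alpha)*\big)1$. The factors commute by flatness, and $W$ permutes them up to sign. Hence $P'$ is anti-invariant at an invariant $\tau$, and it is congruent to $\varpi$ modulo $R_+$. By Lemma \ref{lem:classical}, we can write $P'=\Psi(P)$. Now apply \eqref{eq:main}.
\end{proof}

\begin{remark}
Compactness of $Z$ was used only to know that $X$ and $Y$ are closed and connected and that the two Kirwan maps are surjective. The results therefore hold for any $Z$ with these properties, such as a unitary representation with proper $\mu_T$. For a non-algebraic example, take a complex vector bundle $\mathcal V$ over any closed symplectic manifold. With sufficiently small fibers, Theorem \ref{thmB} computes the genus zero GW potential of the Grassmann bundle $\mathrm{Gr}(k,\mathcal V)$ from that of the $k$-fold fiber product of $\mathbb P(\mathcal V)$.
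\end{remark}

\section{Calculation of the two-point operator of a product}\label{sec:product}

It remains to prove \eqref{eq:split}. We first change the sign of the symplectic form and then pass to a product.

\begin{lemma}\label{lem:conj}
We have $D^{Y^-,\,w_2(Y)+\ep}_{-\tau}=-D^{Y,\ep}_\tau$.
\end{lemma}

\begin{proof}
Let $\dim Y=2n$. Conjugating the domain turns a $J$-holomorphic stable map of class $\beta$ into a $(-J)$-holomorphic stable map of class $-\beta$, with the same area. The complex structure on the virtual tangent space is conjugated. With $k+2$ marked points, the invariants therefore change by the sign $(-1)^{n-3+c_1(\beta)+k+2}$.

There are three further signs. The class $w_2(Y)$ contributes $(-1)^{c_1(\beta)}$. The $k$ insertions of $-\tau$ contribute $(-1)^k$. The Poincar\'e pairing of $Y^-$ contributes $(-1)^n$. The product of the four signs is $-1$.
\end{proof}

The first step of the next proof is Kaufmann's description of the tensor product of Frobenius manifolds along split parameters \cite{Kau}.

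\begin{lemma}\label{lem:kunneth}
Let $M=M_1\times M_2$, $\ep=\ep_1\otimes1+1\otimes\ep_2$ and $\fb=\fb_1\otimes1+1\otimes\fb_2$. Then
\[
D^{M,\ep}_\fb=D^{M_1,\ep_1}_{\fb_1}\otimes1+1\otimes D^{M_2,\ep_2}_{\fb_2}.
\]
\end{lemma}

\begin{proof}
The product formula \cite{Be,HS} states that the genus zero GW class of $M$ in $H^*(\overline{\mathcal M}_{0,m})$, in degree $(\beta_1,\beta_2)$ and with decomposable insertions, is the cup product of the GW classes of the factors, up to the Koszul sign.

Take three arbitrary decomposable insertions, $k$ insertions of $\fb_1\otimes1$, and $l$ insertions of $1\otimes\fb_2$. By the fundamental class axiom, the two classes are pulled back from $\overline{\mathcal M}_{0,3+k}$ and $\overline{\mathcal M}_{0,3+l}$, respectively. The forgetful map
\[
\overline{\mathcal M}_{0,3+k+l}\to\overline{\mathcal M}_{0,3+k}\times\overline{\mathcal M}_{0,3+l}
\]
has degree one. So the invariant of $M$ is the product of the invariants of the factors. Summing over $k$, $l$, $\beta_1$ and $\beta_2$, we see that $*_\fb$ is the tensor product of $*_{\fb_1}$ and $*_{\fb_2}$.

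The classes $[\omega]$ and $\vartheta\fb+[\omega]$ are split. By \eqref{eq:D2}, it follows that
\[
\vartheta D_\fb=\vartheta D_{\fb_1}\otimes1+1\otimes\vartheta D_{\fb_2}.
\]
All three operators $D$ have coefficients in $R_+$, on which $\vartheta$ is injective. The lemma follows.
\end{proof}

Apply Lemma \ref{lem:kunneth} to $M_1=Y^-$ and $M_2=X$, with $\fb_1=-\tau$ and $\fb_2=t$, and then use Lemma \ref{lem:conj}. This gives \eqref{eq:split} and finishes the proof of Theorem \ref{thm:corr}.

\end{document}
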